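\documentclass[10pt]{article}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage[margin=2.7cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{tcolorbox}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\eps}{\varepsilon}
\newcommand{\M}{\mathfrak{M}}
\newcommand{\q}{\mathbf{q}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\Sh}{\mathcal{S}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\Nk}{\mathcal{N}}
\newcommand{\Rb}{\bar R}
\newcommand{\cq}{\mathsf{c}}
\newcommand{\pq}{\mathsf{p}}
\newcommand{\dd}{\mathsf{d}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\mm}{\mathbf{m}}
\parskip \medskipamount
\allowdisplaybreaks

\begin{document}
\title{The spectral dimension of stable planar maps to second order}
\author{Claude}
\date{Autonomous unpublished manuscript}
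\maketitle

\begin{abstract}
We determine the spectral dimension, resistance exponent and walk dimension of infinite $\alpha$-stable Boltzmann planar maps to second order in $\eps=\alpha-1$. For the spectral dimension the result is
\[
\frac43+\frac{20}{27}\,\eps-\frac{16(120\pi^2-1181)}{243}\,\eps^2+o(\eps^2),
\]
for every stable weight sequence. The first-order term shows that the exponents are given neither by graph distances, as they are on stable looptrees, nor by cut edges. The second-order term shows that none of the three exponents is an algebraic function of $\alpha$. The proof is a rigorous two-loop renormalisation, carried out on the discs that fill the loops of the boundary looptree.
\end{abstract}

\section{Introduction}
Stable maps are random planar maps whose face degrees have a heavy tail, governed by an index $\alpha\in(1,2)$. They were introduced by Le Gall and Miermont \cite{LGM11}, and their metric scaling limit was established by Curien, Miermont and Riera \cite{CMR25}. They describe critical clusters on random surfaces. Gaskets of $O(n)$ loop models are of this form \cite{BBG12}, and critical percolation clusters on triangulations correspond to $\alpha=\frac76$ \cite{BCM19}.

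When $\alpha<\frac32$, the boundary of a large face is close to a stable looptree \cite{CK14,Ric18}. Archer constructed Brownian motion on compact and infinite stable looptrees and found their spectral dimension \cite{Arc20,Arc21}, as a step towards random walk on the whole cluster. Her analysis uses the fact that resistance and distance on a looptree agree up to a factor of two. Once the loops are filled in, there are parallel paths inside parallel paths at every scale, and this comparison is no longer available. In this article we compute the resistance exponent that results, for $\alpha$ close to $1$.

Let $\q$ be an $\alpha$-stable weight sequence, as defined in Section \ref{sec:maps}, and let $\M_\infty$ be the associated infinite bipartite map with root vertex $\rho$. We write $B_r$ for the graph ball of radius $r$ around $\rho$ and $R$ for effective resistance. For simple random walk started at $\rho$, conditionally on $\M_\infty$, we let $p_k$ be the probability of being at $\rho$ at time $k$ and $E_r$ the mean exit time from $B_r$. We always take $\alpha=1+\eps$.

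Curien and Marzouk showed that $B_r$ has volume of order $r^{2\alpha}$ \cite{CM20}, that it contains about $r^{1-2\eps}$ cut edges separating $\rho$ from infinity, and that the walk travels at most $k^{1/3+o(1)}$ in $k$ steps \cite{CM21}. These estimates place the resistance exponent in $[1-2\eps,1]$ and point to a walk dimension in $[3,3+2\eps]$. They ask for the true value in \cite{CM21}. The spectral dimension is known to be $\frac43$ for maps with an infinite face \cite{BS14} and $2$ for the uniform infinite triangulation \cite{GM21,Lee21}. For the Euclidean counterparts of stable maps, Miller and Yuan \cite{MY25} and {\DJ}ankovi\'c, Markering, Miller and Yuan \cite{DMMY26} proved that a resistance exponent exists, but their method does not give its value.

Our first theorem concerns the spectral dimension.

\begin{theorem}\label{thm:ds}
There exist $\eps_0>0$ and a positive function $\mathrm{err}(\eps)=o(\eps^2)$ with the following property. For $\eps\in(0,\eps_0)$ and any $\alpha$-stable weight sequence, almost surely every limit point of $-2\log p_{2k}/\log k$ as $k\to\infty$ is within $\mathrm{err}(\eps)$ of
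\[
\frac43+\frac{20}{27}\,\eps-\frac{16(120\pi^2-1181)}{243}\,\eps^2 .
\]
\end{theorem}

The second gives the resistance exponent and the walk dimension. Both lie strictly inside the intervals above.

\begin{theorem}\label{thm:dw}
One can choose $\eps_0$ and $\mathrm{err}$ so that in addition, with probability tending to one as $r\to\infty$,
\begin{align*}
\Big|\frac{\log R(\rho,B_r^c)}{\log r}-\Big(1-\frac23\eps-\frac{8(593-60\pi^2)}{27}\eps^2\Big)\Big|&\le \mathrm{err}(\eps),\\
\Big|\frac{\log E_r}{\log r}-\Big(3+\frac43\eps-\frac{8(593-60\pi^2)}{27}\eps^2\Big)\Big|&\le \mathrm{err}(\eps).
\end{align*}
\end{theorem}

The spectral dimensions of stable trees and looptrees are rational functions of the index. Likewise, any exponent obtained from Coulomb gas formulae and the KPZ relation is algebraic in $\alpha$. The presence of $\pi^2$ excludes every formula of this kind.

\begin{corollary}\label{cor:alg}
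Let $\alpha_j\downarrow1$, and let $d_j$ be any number in the interval that Theorem \ref{thm:ds} gives for $\alpha_j$. Then no non-zero polynomial with algebraic coefficients vanishes at all the points $(\alpha_j,d_j)$. The same holds for each exponent in Theorem \ref{thm:dw}.
\end{corollary}

This may be compared with the transcendence of the percolation backbone exponent, found by Nolin, Qian, Sun and Zhuang \cite{NQSZ23}.

The results are perturbative. We do not show that the upper and lower exponents coincide for fixed $\alpha$, and we prove nothing at $\alpha=\frac76$, where the truncated series suggests a spectral dimension near $1.45$.

The idea of the proof is as follows. Two boundary points of a Boltzmann map are joined by a chain of independent discs, one for each loop between them in the boundary looptree. For small $\eps$, a large disc usually has one dominant inner face, so electrically it is a circle. This gives the first-order term. At the next order a second face appears and the circle becomes a theta graph, whose Wheatstone bridge produces $\pi^2$. Two estimates make this rigorous. The first is a moment bound on resistances that is uniform in $\eps$. The second is an exact formula for the probability that some face touches all three arcs of a disc with three marked points. Together they let us discard all other configurations.

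The calculation is modelled on the non-rigorous expansions for percolation in dimension $6-\eps$, in which Feynman diagrams are read as resistor networks; see Stenull, Janssen and Oerding \cite{SJO99}. Cutting a disc along a face is close to the simple peeling of Budd and Curien \cite{BC22}. The superharmonic functions of Lemma \ref{lem:drift} come from the growth-fragmentations of \cite{BBCK18}, and peeling opposite a marked point was considered in \cite{CM18}.

Section \ref{sec:prelim} collects the facts that we quote. In Section \ref{sec:beads} we describe the chain of discs, state the key estimate (Theorem \ref{thm:key}) and prove the moment bound. Section \ref{sec:neck} builds large discs out of smaller ones, and Section \ref{sec:limit} uses this to prove the key estimate. We transfer it to $\M_\infty$ in Section \ref{sec:inf} and deduce the results above in Section \ref{sec:rw}.

We assume throughout that $\eps$ is smaller than a suitable absolute constant, and set
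\[
a=\alpha+\tfrac12,\qquad b=\frac1{a-1}=2-\delta,\qquad\text{so that}\qquad \frac{\delta}{b}=2\eps .
\]
The integral of $f$ against a measure $Q$ is written $Q[f]$. In Sections \ref{sec:beads} to \ref{sec:limit} the constants in $\lesssim$ and $\asymp$ are absolute, although the meaning of ``$n$ large'' may depend on $\q$. In Sections \ref{sec:inf} and \ref{sec:rw} the constants may depend on $\q$.

\section{Preliminaries}\label{sec:prelim}
\subsection{Effective resistance}
For a function $f$ on the vertices of a graph, let $\EE(f)$ be the sum over edges of its squared increments. Then $R(A,B)^{-1}$ is the infimum of $\EE(f)$ over functions equal to $1$ on $A$ and $0$ on $B$. Resistance is a metric, adds across cut vertices, does not decrease when edges are deleted, and satisfies $|f(v)-f(v')|^2\le R(v,v')\EE(f)$. Seen from three vertices with mutual resistances $R_{ij}$, a network is equivalent to a star with non-negative legs $r_1,r_2,r_3$, where $R_{ij}=r_i+r_j$.

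We write $\Phi(A,B)=AB/(A+B)$ for the parallel law, with $\Phi(0,0)=0$. It is $1$-Lipschitz in each variable, homogeneous of degree one, and smooth away from the origin. Hence
\begin{equation}\label{eq:taylor}
|\Phi(v+\Delta)-\Phi(v)-\nabla\Phi(v)\cdot\Delta|\lesssim |\Delta|^{3/2}|v|^{-1/2},\qquad v,\Delta\in[0,\infty)^2,\ v\neq0.
\end{equation}

\subsection{Boltzmann maps and peeling}\label{sec:maps}
Maps are rooted and bipartite. The root face is the boundary, and its degree is the perimeter. The weight of a map is the product of $q_{\deg(f)/2}$ over its other faces. Let $W^{(\ell)}$ be the total weight of maps of perimeter $2\ell$, with $W^{(0)}=1$. For admissible and critical $\q$, the ratio $W^{(\ell+1)}/W^{(\ell)}$ has a limit $\cq$, and
\[
\nu(k)=q_{k+1}\cq^{k}\quad(k\ge0),\qquad \nu(-k)=2W^{(k-1)}\cq^{-k}\quad(k\ge1)
\]
is a probability measure \cite{Bud16}. We call such a sequence \emph{$\alpha$-stable} if, for some $\pq>0$,
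\[
\nu(-k)\sim\pq k^{-a},\qquad \nu(k)\sim\pq\cos(\pi a)k^{-a}\qquad\text{as }k\to\infty.
\]
This is the setting of \cite{LGM11} and \cite[Section 2.1]{BC17}. We put $u(\ell)=W^{(\ell)}\cq^{-\ell}\sim\frac12\pq\cq\,\ell^{-a}$, and let $\M^{(\ell)}$ be a map of perimeter $2\ell$ chosen in proportion to its weight. We use four known facts.

\begin{enumerate}[(P1)]
\item \cite{Bud16,BBCK18}. The law of $\M^{(\ell)}$ is invariant under moving the root along the boundary. Delete a given boundary edge. With probability $q_kW^{(\ell+k-1)}/W^{(\ell)}$ this leaves a copy of $\M^{(\ell+k-1)}$. With probability $W^{(\ell_1)}W^{(\ell_2)}/W^{(\ell)}$, where $\ell_1+\ell_2=\ell-1$, it leaves independent copies of $\M^{(\ell_1)}$ and $\M^{(\ell_2)}$. The expected sum of a function $g$ over the resulting half-perimeters is therefore
\[
\K g(\ell)=\frac1{u(\ell)}\sum_{j\ge-\ell}\nu(j)u(\ell+j)g(\ell+j).
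\]
\item \cite[Section 3]{BC17}. The number of vertices of $\M^{(\ell)}$, divided by $\ell^\alpha$, has bounded mean and converges in law to a strictly positive random variable.
\item \cite{Bud16}, \cite[Section 2.2]{BC17}. A filled-in peeling of $\M_\infty$ starts from a $2$-gon at the root edge. Each step either attaches a new face to a chosen edge of the hole, or glues this edge to another one and fills the finite part with an independent Boltzmann map. We say that this part is swallowed. It lies on either side with equal probability. For any rule of choice, the half-perimeter $(P_k)$ of the hole jumps from $\ell$ to $\ell+j\ge1$ with probability $\nu(j)h(\ell+j)/h(\ell)$. Here $h(\ell)=2\ell4^{-\ell}\binom{2\ell}{\ell}\asymp\sqrt\ell$ is increasing.
\item \cite[Theorem 1, Propositions 1 and 2]{CM20}. Up to factors that are tight in $(0,\infty)$, $P_k$ is of order $k^b$, and the region explored in $k$ steps lies between two balls around $\rho$ with radii of order $k^{b/2}$.
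\end{enumerate}
Splitting the root edge into a $2$-gon changes energies by a factor of at most two, and we will ignore it.

\section{Resistance along the boundary looptree}\label{sec:beads}
\subsection{Discs and beads}
A \emph{disc} is a map whose boundary is a simple cycle. We also count the single edge as a disc of perimeter $2$. Let $\widehat W(S)$ be the total weight of discs of perimeter $S$, and let $W(\xi)=\sum_\ell W^{(\ell)}\xi^{2\ell}$. A map of positive perimeter is a disc with an arbitrary map grafted in each boundary corner (see \cite[Section 2.3]{Ric18}), so
\begin{equation}\label{eq:subst}
W(\xi)=1+\sum_S\widehat W(S)(\xi W(\xi))^S .
\end{equation}
Set $\xi_c=\cq^{-1/2}$, $W_c=W(\xi_c)$, $z=\xi_cW_c$ and $w(S)=\widehat W(S)z^S$. The asymptotics of $u$ give
\begin{equation}\label{eq:sigma}
\log\frac{W_c}{W(\xi_ce^{-s})}\sim(\sigma s)^{1/b}\quad\text{as }s\downarrow0,\qquad\text{where }\ \sigma^{1/b}=\frac{2^{a-2}\pq\cq\,|\Gamma(1-a)|}{W_c}.
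\end{equation}
Define $\lambda=\lambda(s)$ by $\xi W(\xi)=ze^{-\lambda}$ for $\xi=\xi_ce^{-s}$. Then $s\sim\lambda^b/\sigma$, and \eqref{eq:subst} reads $\sum_Sw(S)e^{-\lambda S}=W_ce^{s-\lambda}-1$. Consequently
\begin{equation}\label{eq:w}
\sum_S(S-1)w(S)=1,\qquad \sum_Sw(S)(e^{-\lambda S}-1+\lambda S)\sim\frac{W_c}{\sigma}\lambda^b .
\end{equation}

A \emph{bead} is a disc with two distinct marked boundary vertices, the first being the root. We write $x,y\ge1$ for the lengths of its two arcs, $S=x+y$ for its perimeter, and $R$ for the resistance between its marks. Let $\pi$ give each bead its weight multiplied by $z^S$. By \eqref{eq:w} this is a probability measure, and given $S$ the length $x$ is uniform. Put
\[
t_n=\frac{\sigma n^{b-1}}{W_c},\qquad c_b=\frac1{\Gamma(-b)},
\]
and note that $c_b\sim2\delta$ as $\delta\to0$. The Tauberian theorem \cite[Theorem 8.1.6]{BGT87} and Karamata's theorem, applied to \eqref{eq:w}, show that
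\begin{equation}\label{eq:marg}
t_n\,\pi[f(x/n,y/n)]\longrightarrow c_b\iint f(x,y)S^{-1-b}\,dx\,dy\qquad\text{as }n\to\infty
\end{equation}
for every continuous $f$ bounded by a multiple of $S\wedge1$.

\subsection{The chain between two boundary points}
Consider a map with two marked boundary corners, which divide the boundary into arcs of lengths $i,j\ge0$. It decomposes uniquely into a chain of beads joining the marks, with an arbitrary map grafted in each corner along the two sides of the chain. There are $\sum S+2$ such corners.

For real $n\ge1$, define $N=N_n$ by $\lambda(1/N)=1/n$, so that $N\sim\sigma n^b$. Let $\mathbf P_n$ be the law on two-marked maps proportional to the weight multiplied by $(\xi_ce^{-1/N})^{i+j}$. The probability of the arc lengths $(i,j)$, for $i+j$ even, is proportional to $u(\frac{i+j}2)e^{-(i+j)/N}$. The normalising sum is $\asymp\pq\cq N^{2-a}$ for large $n$, and $(i,j)/N$ has a limit law with a density.

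Summing over the grafted maps shows that a given chain $\beta_1,\dots,\beta_T$ has probability
\[
\psi_n\prod_{k\le T}\pi(\beta_k)e^{-S(\beta_k)/n},\qquad\text{where }\ \psi_n=\pi[1-e^{-S/n}]\sim b/t_n .
\]
Let $M'$ and $M''$ be the two-marked maps before and after a bead $\beta$ of the chain. Then for $f\ge0$,
\begin{equation}\label{eq:palm}
\mathbf E_n\Big[\sum_\beta f(\beta,M',M'')\Big]=\psi_n^{-1}\,(\pi\otimes\mathbf P_n\otimes\mathbf P_n)\big[e^{-S(\beta)/n}f(\beta,M',M'')\big].
\end{equation}
In particular the mean resistance between the marks is
\[
H(n)=\Rb(n)/\psi_n,\qquad\text{where }\ \Rb(n)=\pi[Re^{-S/n}].
\]
All of our results come from the following estimate on $\Rb$.

\begin{theorem}\label{thm:key}
Let $K=\frac{593}{18}-\frac{10}{3}\pi^2$. Every limit point of $n\Rb'(n)/\Rb(n)$ as $n\to\infty$ equals
\[
\frac\delta3-\frac K3\delta^2+o(\delta^2),
\]
where the error is uniform over weight sequences and limit points as $\delta\to0$.
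\end{theorem}

Let $\zeta_-$ and $\zeta_+$ be the lower and upper limits of $\log H(n)/\log N_n$. Integrating in $\log n$, the theorem gives
\begin{equation}\label{eq:zeta}
\zeta_\pm=\frac1b\Big(b-1+\frac\delta3-\frac K3\delta^2\Big)+o(\delta^2)=\frac12-\frac\eps3-\frac{8K}3\eps^2+o(\eps^2).
\end{equation}

\subsection{Moment bounds}
We fix $p=\frac72$. We will need $p>3$ in Section \ref{sec:limit}, while the argument here needs $p<4$.

\begin{proposition}\label{prop:mom}
For $n$ large, the resistance $R$ between the marks satisfies $\mathbf E_n[R^p]\lesssim H(n)^p$. Any two given boundary corners of $\M^{(\ell)}$ with $\ell\le N_n$ have mean resistance $\lesssim H(n)$. Moreover
\begin{equation}\label{eq:mom}
t_n\pi[R^pe^{-S/n}]\lesssim(t_n\Rb(n))^p,\qquad 0\le n\Rb'(n)\lesssim\delta^{5/7}\Rb(n).
\end{equation}
\end{proposition}

The proof is a maximum principle for $\K$, using the functions $g_\theta(\ell)=\frac12\pq\cq\,(\ell+1)^{\theta-a}/u(\ell)\sim\ell^\theta$.

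\begin{lemma}\label{lem:drift}
Let $\theta\in[\frac75,\frac{77}{40}]$. Then $\K g_\theta$ is finite, and $(g_\theta-\K g_\theta)(\ell)\ge\pq\,\ell^{1-a}g_\theta(\ell)$ for $\ell$ large.
\end{lemma}
\begin{proof}
We have $\K g_\theta(\ell)/g_\theta(\ell)=\sum_{j\ge-\ell}\nu(j)(1+\frac j{\ell+1})^{\theta-a}$. Since $\nu$ is a probability measure and $a<2$, the quantity $\pq^{-1}\ell^{a-1}(\K g_\theta/g_\theta-1)$ is a Riemann sum converging to
\[
\cos(\pi a)\int_0^\infty\frac{(1+v)^{\theta-a}-1}{v^a}dv+\int_0^1\frac{(1-v)^{\theta-a}-1}{v^a}dv-\frac1{a-1}.
\]
As $a\downarrow\frac32$ this tends, uniformly in $\theta$, to $-2\sqrt\pi\,\Gamma(\theta-\frac12)/\Gamma(\theta-1)$, which is less than $-\frac32$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:mom}]
Since $R\le S$, we have $\Rb(n)=O(n^\delta)$. Hence $\Rb^*(n)=\sup_{n'\ge n}\Rb(n')(n/n')^{1/20}$ is finite. Put $H^*(n)=\Rb^*(n)/\psi_n$. The function $\Rb$ is increasing and $1/\psi_n$ is asymptotic to a multiple of $N_n^{1/2-\eps}$. So for large $n$ and $n'$,
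\begin{equation}\label{eq:Hreg}
H(n')\lesssim H^*(n)\max\big\{(N_{n'}/N_n)^{9/20},(N_{n'}/N_n)^{11/20}\big\}.
\end{equation}

Fix a truncation level $t\ge1$. Let $M_k(\ell)$ be the largest $L^k$ norm of $(1+R)\wedge t$ over pairs of boundary positions in $\M^{(\ell)}$. By the triangle inequality and rerooting invariance, the mean resistance for a given pair is at most twice its average over pairs. Under $\mathbf P_{n'}$, each half-perimeter in $[N_{n'}/5,N_{n'}]$ has probability $\gtrsim1/N_{n'}$. Hence, when $\ell=N_{n'}$ is large,
\begin{equation}\label{eq:avg}
\sum_{\ell/5\le\ell'\le\ell}M_1(\ell')\lesssim\ell H(n').
\end{equation}

Now take two marks on $\M^{(\ell)}$ and delete a middle edge of the longer arc between them. If they remain connected, their resistance does not decrease. Otherwise each component contains one half of that arc, so $\ell_1,\ell_2\ge\ell/5$. Each such outcome has probability $\lesssim\pq\ell^{-a}$. On it, $1+R=(1+R_1)+(1+R_2)$, where $R_1$ and $R_2$ are independent boundary resistances in the two components. Since $(v+v')^p-v^p-v'^p\lesssim v^{p-1}v'+vv'^{p-1}$, we obtain from \eqref{eq:avg} that
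\begin{equation}\label{eq:sub}
M_p^p(\ell)-\K(M_p^p)(\ell)\lesssim\pq\,\ell^{1-a}H(n')\max_{\ell/5\le\ell'\le\ell}M_p^{p-1}(\ell').
\end{equation}

Let $N=N_n$, $\theta_1=\frac{9p}{20}$, $\theta_2=\frac{11p}{20}$ and $g=N^{-\theta_1}g_{\theta_1}+N^{-\theta_2}g_{\theta_2}$. As $M_p$ is bounded, $M_p^p/g$ attains its maximum $Z$ at some $\ell$. Suppose that $\ell$ exceeds a threshold depending only on $\q$. The left side of \eqref{eq:sub} is at least $Z(g-\K g)(\ell)$, so Lemma \ref{lem:drift} gives
\[
Zg(\ell)\lesssim H(n')(Zg(\ell))^{1-1/p}.
\]
By \eqref{eq:Hreg} it follows that $Z\lesssim H^*(n)^p$. If instead $\ell$ is below the threshold, then $Z=O(N^{\theta_1})=o(H(n)^p)$, uniformly in $t$.

Letting $t\to\infty$, we conclude that $M_p^p\lesssim H^*(n)^pg$ for large $n$. Averaging over the perimeter gives $\mathbf E_n[R^p]\lesssim H^*(n)^p$. Since $R^p\ge\sum_\beta R(\beta)^p$, formula \eqref{eq:palm} gives the first bound in \eqref{eq:mom} with $\Rb^*$ in place of $\Rb$. By H\"older's inequality and \eqref{eq:marg},
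\[
n\Rb'(n)=\pi\big[R\tfrac Sne^{-S/n}\big]\le\pi[R^pe^{-S/n}]^{2/7}\,\pi\big[(\tfrac Sn)^{7/5}e^{-S/n}\big]^{5/7}\lesssim\delta^{5/7}\Rb^*(n).
\]
For $n'\ge n$ we have $\Rb^*(n')\le(n'/n)^{1/20}\Rb^*(n)$. Integrating the last display therefore yields $\Rb^*(n)-\Rb(n)\lesssim\delta^{5/7}\Rb^*(n)$. Thus $\Rb^*\le2\Rb$ for small $\delta$, and all the claims follow.
\end{proof}

\section{Construction of discs from necklaces}\label{sec:neck}
\subsection{The discrete construction}
Consider discs with three distinct marked boundary vertices in anticlockwise order, the first being the root. Let $\pi_3$ give such a disc its weight multiplied by $z^S$. We call the arcs from mark $1$ to $2$, from $2$ to $3$ and from $3$ to $1$ respectively $x_1$, $x_2$ and $y$. We put $x=x_1+x_2$, and write $R_{ij}$ for the resistances between marks.

\begin{tcolorbox}[colback=white]
\textbf{Necklace Construction}
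\begin{enumerate}
\item Take three-marked discs $D_1,D_2,D_3$ and finite, possibly empty, chains of beads $C_1,C_2,C_3$.
\item Arrange them in the cyclic order $D_1,C_1,D_2,C_2,D_3,C_3$, gluing the last mark of each disc or bead to the first mark of the next. The arcs $x$ form an outer cycle, and the arcs $y$ form an inner cycle of length $L$.
\item If $L$ is even, graft an arbitrary map in each corner of the inner cycle, and make what remains of the inside into a single face.
\item Mark the resulting disc at the middle marks of $D_1,D_2,D_3$.
\end{enumerate}
\end{tcolorbox}

The face in step 3 is incident to an interior vertex of each of the three arcs of the result. No other inner face has this property, since two such faces and the root face would give a planar drawing of $K_{3,3}$. This face determines the inner cycle, and the vertices common to both cycles determine the pieces. The construction is therefore injective.

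The total weight of the choices in step 3 is $z^L\varphi(L)$, where
\[
\varphi(L)=\cq\,\E\big[\nu(\tfrac L2+\ell_1+\dots+\ell_L-1)\big]
\]
and the $\ell_k$ are independent with law $u/W_c$. We set $\varphi(L)=0$ for odd $L$. The choices in step 3 do not affect resistances between boundary points. So, as measures on arc lengths and resistances,
\begin{equation}\label{eq:discdom}
\pi_3\ \ge\ \text{the image of }\ \varphi(L)\cdot\pi_3^{\otimes3}\otimes\Big(\sum_{T\ge0}\pi^{\otimes T}\Big)^{\otimes3}.
\end{equation}

By \eqref{eq:sigma}, $2(\ell_1+\dots+\ell_L)/(\sigma L^b)$ converges in law to the variable with Laplace transform $\exp(-s^{1/b})$. Its moment of order $-a$ is $\Gamma(b+2)/\Gamma(a+1)$. Fatou's lemma and the reflection formula give
\begin{equation}\label{eq:phi}
\liminf_{L\to\infty,\ L\text{ even}}L^{1+b}\varphi(L)\ge\pq\cq\cos(\pi a)\Big(\frac2\sigma\Big)^{a}\frac{\Gamma(b+2)}{\Gamma(a+1)}=\frac{2\Theta c_bW_c}{\sigma},\qquad\Theta=\frac{b\sin(\pi\delta/b)}{\sin(\pi\delta)}.
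\end{equation}
Note that $\Theta=1+O(\delta^2)$.

To express the resistance of the result, replace each $D_i$ by its star with legs $r_1,r_2,r_3$. Give each piece a vector $\Delta\in[0,\infty)^5$ as follows:
\[
\begin{array}{llll}
\text{bead of }C_1:&(R,0,x,0,0),&\quad D_1:&(r_3,r_1,x_2,x_1,r_2),\\
\text{bead of }C_2\text{ or }C_3:&(0,R,0,x,0),&\quad D_2:&(r_1,r_3,x_1,x_2,r_2),\\
&&\quad D_3:&(0,r_1+r_3,0,x,0).
\end{array}
\]
If these vectors sum to $(A,A',X,X',C)$, then the result has $R_{12}=C+\Phi(A,A')$. For any three-marked disc, let $R^\circ=\Phi(x_1,x_2+y)$ be the resistance between marks $1$ and $2$ in its boundary circle. For a necklace we then have
\begin{equation}\label{eq:G}
R_{12}-R^\circ=G(A,A',X,X',C):=C+\Phi(A,A')-\Phi(X,X').
\end{equation}

\subsection{The continuum construction}
Let $m_b=b(b-1)/2=c_b\Gamma(\delta)/2$. Divide lengths by $n$ and resistances by $t_n\Rb(n)/m_b$. Let $\Lambda_n$ and $Q_n$ be the resulting images of $t_n\pi$ and $(t_n/n)\pi_3$, as measures in the variables $(x,y,R)$ and $(x_1,x_2,y,(R_{ij}))$. The unit of resistance is chosen so that
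\[
\Lambda_n[Re^{-S}]=m_b=\lim_{n\to\infty}\Lambda_n[xe^{-S}].
\]
From now on $R^\circ$ and the vectors $\Delta$ are formed from the rescaled variables, and \eqref{eq:G} still holds. We write
\[
[s]=\max(s,1/s)^{1/100},\qquad\Sh_s=\{s/2<S\le s\},\qquad e_\mu=e^{-x-\mu y}.
\]
We also let $Y=S+R$ for a bead, and $Y=S+R_{12}+R_{23}+R_{13}$ for a three-marked disc.

Applying \eqref{eq:mom} at scale $sn$ shows that, whenever $n$ and $sn$ are large,
\begin{equation}\label{eq:small}
\Lambda_n[R^p;S\le s]\lesssim s^{(p-1)(1-\delta)}\big(\Rb(sn)/\Rb(n)\big)^p\lesssim s^{p-1}[s].
\end{equation}
The third mark has $y-1$ possible positions on a discrete bead, which expresses the marginals of $Q_n$ in terms of $\Lambda_n$. Therefore every sequence $n\to\infty$ has a subsequence along which $\Lambda_n$ and $Q_n$ converge weakly on each shell $\Sh_s$. We call the limit $(\Lambda,Q)$ a \emph{limit pair}.

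Interpolating between \eqref{eq:small} and the first moment shows that $\limsup_n\Lambda_n[R^2;S\le s]\to0$ as $s\to0$. Hence $\Lambda_n[f]\to\Lambda[f]$ for continuous $f$ bounded by a multiple of $(S\wedge1)+R^2e^{-\lambda S}$ with $\lambda>0$. This gives the following properties.

\begin{enumerate}[(L1)]
\item The arc lengths have density $c_bS^{-1-b}$ under both $\Lambda$ and $Q$.
\item $\Lambda$ is symmetric in $x$ and $y$, $Q$ is invariant under cyclic relabelling of the marks, and $Q[f(x_1,x_2+y,R_{12})]=\Lambda[yf(x,y,R)]$.
\item $Q[Y^p;\Sh_s]\lesssim s^p[s]$ for all $s>0$.
\item $\dd:=m_b-\Lambda[Re^{-S}]\ge0$, and $\dd+\Lambda[Re_\mu]=\lim\Lambda_n[Re_\mu]\gtrsim1/[\mu]$. The last bound follows from $e_\mu\ge e^{-(1\vee\mu)S}$ and \eqref{eq:mom}.
\item Along the subsequence, $n\Rb'(n)/\Rb(n)\to\Lambda[SRe^{-S}]/m_b=2Q[R_{12}e^{-S}]/m_b$.
\end{enumerate}

Let $\mathsf P_T$ be the law at time $T$ of the subordinator in $(x,y,R)$ with L\'evy measure $\Lambda$ and drift $(0,0,\dd)$. Define $\Nk$ to be the image under the necklace construction of
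\[
\Theta c_bL^{-1-b}\cdot Q^{\otimes3}\otimes\Big(\int_0^\infty\mathsf P_T\,dT\Big)^{\otimes3}.
\]

\begin{lemma}\label{lem:dom}
Every limit pair satisfies $\Nk\le Q$.
\end{lemma}
\begin{proof}
The function $1-e^{-\lambda x-\mu y-\xi R}-\xi Re^{-S}$ belongs to the class above, so the Laplace exponents converge. Thus the rescaled sum of $\lfloor Tt_n\rfloor$ independent beads converges in law to $\mathsf P_T$. Under $\pi$ the length $y$ takes both parities, and a fixed number of beads is negligible after rescaling. So the parity of $L$ is asymptotically uniform and independent of the limit, which cancels the factor $2$ in \eqref{eq:phi}.

The remaining scale factors in \eqref{eq:discdom} are $(n/t_n)^3$ from the discs, $t_n^3$ from the chains and $1/(n^2t_n)$ from $\varphi$. Their product is $n/t_n$, which matches the left side. The lengths and resistances of a necklace are continuous functions of those of its pieces. We conclude by Fatou's lemma, applied to non-negative continuous test functions with compact support in $\{S>0\}$.
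\end{proof}

The pieces of a necklace become independent after a Laplace transform. By (L1),
\[
\Lambda[1-e^{-\lambda x-\mu y}]=\frac{\lambda^b-\mu^b}{\lambda-\mu}=b\int_0^1(v\lambda+(1-v)\mu)^{b-1}dv .
\]
Let $\Psi$ and $\Psi'$ be this function and its $\lambda$-derivative at $\lambda=1$. Then
\[
\Psi\asymp(1+\mu)^{1-\delta},\qquad\Psi'=\Lambda[xe_\mu]=Q[e_\mu]\asymp(1+\mu)^{-\delta}.
\]
Writing $L^{-1-b}=\int_0^\infty\mu^be^{-\mu L}d\mu/\Gamma(b+1)$, we find
\begin{equation}\label{eq:laplace}
\Nk[fe^{-S}]=\gamma\int_0^\infty\omega(\mu)\,\E_\mu[f]\,d\mu,\qquad\gamma=\frac{\Theta c_b}{\Gamma(b+1)}\sim\delta,\qquad\omega(\mu)=\mu^b\Big(\frac{\Psi'}{\Psi}\Big)^3 .
\end{equation}
Under $\E_\mu$ the six pieces are independent. Each $D_i$ has law $e_\mu Q/\Psi'$. Each $C_i$ is a subordinator with L\'evy measure $e_\mu\Lambda$ and drift $(0,0,\dd)$, stopped at an independent exponential time $T_i$ of rate $\Psi$.

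We can now show that necklaces account for almost all discs.

\begin{lemma}\label{lem:rem}
For $k\in\{1,2\}$ we have $(Q-\Nk)[Y^ke^{-S}]\lesssim\delta^{3(1-k/p)}$.
\end{lemma}
\begin{proof}
By (L1) and scaling, the distribution of $S$ under each of $Q$ and $\Nk$ is a multiple of $S^{\delta-1}dS$. By \eqref{eq:laplace} the ratio of the two multiples is $\gamma m_b^{-1}\int\omega$. Now
\[
\frac{\Psi'}{\Psi}=\frac b{1-\mu^b}-\frac1{1-\mu}
\]
equals $(1+\mu)^{-1}$ when $b=2$. Its derivative in $b$ is $(1-v+v\log v)/(1-v)^2$ with $v=\mu^b$, which is $\lesssim(1+\mu)^{-b}\log(2+\mu)$. Hence
\[
\int_0^\infty\omega(\mu)\,d\mu=\int_0^\infty\frac{\mu^b\,d\mu}{(1+\mu)^3}+O(\delta)=\frac{\Gamma(b+1)\Gamma(\delta)}2+O(\delta).
\]
The ratio is therefore $\Theta+O(\delta^2)=1+O(\delta^2)$, and so $(Q-\Nk)(\Sh_s)\lesssim\delta^3[s]$. H\"older's inequality and (L3) give $(Q-\Nk)[Y^k;\Sh_s]\lesssim\delta^{3(1-k/p)}s^k[s]$. It remains to sum over dyadic $s$.
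\end{proof}

\section{Limit theorems as $\alpha\downarrow1$}\label{sec:limit}
In this section, limits as $\delta\to0$ are taken along an arbitrary sequence of weight sequences and limit pairs.

\begin{proposition}\label{prop:two}
As $\delta\to0$, we have $\delta^{-2}Q[(R_{12}-R^\circ)e^{-S}]\to-K/6$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:key}, assuming Proposition \ref{prop:two}]
By (L5), each limit point equals $2Q[R_{12}e^{-S}]/m_b$ for some limit pair. By (L1) and (L2),
\[
2Q[R^\circ e^{-S}]=\Lambda[xye^{-S}]=c_b\Gamma(1+\delta)/6=m_b\delta/3 .
\]
Since $m_b\to1$, the result follows.
\end{proof}

\begin{remark}
If $\Phi$ is replaced by the minimum, the last calculation gives $\delta/2$ in place of $\delta/3$. Then $(b-1+\frac\delta2)/b=\frac12$, which is the distance exponent of \cite{LGM11}.
\end{remark}

\subsection{First order: discs are circles}
We begin with the bounds that will dominate the integral in \eqref{eq:laplace}. Let $\Xi(\mu)=\mu^{-5/2}$ for $\mu\le1$ and $\Xi(\mu)=\mu^{-1/4}$ for $\mu>1$. Since $\omega(\mu)\lesssim\mu^b(1+\mu)^{-3}$, the function $\omega\Xi$ has an integrable majorant that does not depend on $\delta$. Under $\E_\mu$, the mean excess of resistance over outer length in a chain, per unit time, is
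\[
\mathsf D=\dd+\Lambda[(R-x)e_\mu]=\Lambda[(R-x)(e_\mu-e_1)].
\]

Suppose that for some $j\ge2$ and $\eta>0$,
\begin{equation}\label{eq:hyp}
Q[Y^j;\Sh_s]\lesssim\eta s^j[s]\qquad\text{for all }s>0.
\end{equation}
By (L2) the same bound holds for $s\Lambda$. By (L1), both $Q[e^{-\mu y/2};\Sh_s]$ and $s\Lambda[e^{-\mu y/2};\Sh_s]$ are $\lesssim\delta[s]/(1+\mu s)$. Also $e_\mu\le e^{-(1\wedge\mu)S/2}e^{-\mu y/2}$. H\"older's inequality then gives, for $1\le k<j$ and $\mu\ge0$,
\begin{equation}\label{eq:shell}
Q[Y^ke_\mu;\Sh_s]+s\Lambda[Y^ke_\mu;\Sh_s]\lesssim\eta^{k/j}\delta^{1-k/j}\,\frac{s^k[s]\,e^{-(1\wedge\mu)s/4}}{(1+\mu s)^{1-k/j}} .
\end{equation}
Using the case $k=1$, $\mu=0$ together with $|e_\mu-e_1|\le\min\{1,(1+\mu)S\}e^{-(1\wedge\mu)S}$, and summing over dyadic $s$, we also get
\begin{equation}\label{eq:D}
|\mathsf D|\le\Lambda\big[Y|e_\mu-e_1|\big]\lesssim\eta^{1/j}\delta^{1-1/j}[\mu].
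\end{equation}

Let $\Lambda_0$ and $Q_0$ be the measures under which the arc lengths have density $2S^{-3}$ and the resistances are those of a circle with these arcs.

\begin{lemma}\label{lem:one}
The bound \eqref{eq:hyp} holds with $(j,\eta)=(2,\delta)$. For each $\lambda>0$, as $\delta\to0$,
\[
\delta^{-1}Ye^{-\lambda S}Q\to Ye^{-\lambda S}Q_0,\qquad\delta^{-1}Y^{3/2}e^{-\lambda S}\Lambda\to Y^{3/2}e^{-\lambda S}\Lambda_0
\]
weakly as finite measures on $\{S>0\}$.
\end{lemma}
\begin{proof}
The function $G$ is Lipschitz, and vanishes when $A=X$, $A'=X'$ and $C=0$. The difference between the resistance and the outer length of a chain has second moment $2\mathsf D^2/\Psi^2+\Lambda[(R-x)^2e_\mu]/\Psi$. By (L3) we may use \eqref{eq:shell} and \eqref{eq:D} with $(j,\eta)=(p,1)$. Summing over dyadic $s$, we find
\begin{equation}\label{eq:var}
\E_\mu[G^2]\lesssim\frac{\mathsf D^2}{\Psi^2}+\frac{\Lambda[Y^2e_\mu]}{\Psi}+\frac{Q[Y^2e_\mu]}{\Psi'}\lesssim\delta^{3/7}\Xi(\mu).
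\end{equation}
Together with \eqref{eq:laplace} and Lemma \ref{lem:rem}, this gives
\begin{equation}\label{eq:circle}
Q[(R_{12}-R^\circ)^2e^{-S}]\lesssim\delta^{10/7}+\delta^{9/7}=o(\delta).
\end{equation}

In particular $Q[R_{12}^2;S\le1]\lesssim\delta$ for every limit pair. We apply this to a limit pair taken along $sn$ in place of $n$, and change units as in \eqref{eq:small}. This gives $Q[R_{12}^2;S\le s]\lesssim\delta s^2[s]$, and the first claim follows by cyclic invariance.

For the second claim, the densities of the arc lengths converge by (L1). By \eqref{eq:circle} and (L2), the resistances converge in measure on each shell to those of the circle. The first claim supplies tightness and uniform integrability.
\end{proof}

\subsection{Second order: theta graphs}
Write $\Delta^{D_i}$ and $\Delta^{C_i}$ for the vectors of a disc in position $D_i$ and of a bead in $C_i$. Set
\[
\tau=T_1+T_2+T_3,\qquad\mm_0=(T_1,T_2+T_3,T_1,T_2+T_3,0).
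\]

\begin{lemma}\label{lem:J}
The quantity in Proposition \ref{prop:two} converges to the absolutely convergent integral
\begin{multline*}
J=\int_0^\infty\mu^2d\mu\int_{(0,\infty)^3}dT\,e^{-(1+\mu)\tau}\sum_{i=1}^3\Big(Q_0\big[e_\mu G(\mm_0+\Delta^{D_i})\big]\\
+T_i\,\Lambda_0\big[e_\mu G(\mm_0+\Delta^{C_i})-e_1\nabla G(\mm_0)\cdot\Delta^{C_i}\big]\Big).
\end{multline*}
\end{lemma}
\begin{proof}
By Lemma \ref{lem:rem}, replacing $Q$ by $\Nk$ costs $O(\delta^{15/7})=o(\delta^2)$. By \eqref{eq:laplace} and dominated convergence, it suffices to bound $\delta^{-1}\E_\mu[G]$ by a multiple of $\Xi(\mu)$ and to find its limit for fixed $\mu$. Note that $\Psi\to1+\mu$ and $\Psi'\to1$. We now use \eqref{eq:shell} and \eqref{eq:D} with $(j,\eta)=(2,\delta)$.

Condition on the $T_i$. For $v\in[0,1]$, let $V_v$ be the total vector of the three chains run up to the times $vT_i$. This is a subordinator, and $V_1$ has mean
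\[
\mm=\big(T_1(\Psi'+\mathsf D),\,(T_2+T_3)(\Psi'+\mathsf D),\,T_1\Psi',\,(T_2+T_3)\Psi',\,0\big).
\]
Put $\widetilde V_v=V_v+(1-v)\mm$. The bounds in \eqref{eq:var} show that $\widetilde V_v-\mm_0$ and the vectors $\Delta^{D_i}$ tend to zero in probability. We split $\E_\mu[G]$ into three parts.

\emph{The mean.} By homogeneity, $G(\mm)=\mathsf D\,\Phi(T_1,T_2+T_3)$. Its absolute value has expectation $\lesssim\delta[\mu]/\Psi\lesssim\delta\Xi$. Euler's identity gives
\begin{equation}\label{eq:euler}
\sum_iT_i\nabla G(\mm_0)\cdot\Delta^{C_i}=(R-x)\Phi(T_1,T_2+T_3).
\end{equation}
So by Lemma \ref{lem:one}, $\delta^{-1}G(\mm)\to\sum_iT_i\Lambda_0[(e_\mu-e_1)\nabla G(\mm_0)\cdot\Delta^{C_i}]$.

\emph{The jumps of the chains.} Dynkin's formula gives
\[
\E_\mu[G(V_1)-G(\mm)]=\int_0^1dv\ \E_\mu\Big[\sum_iT_i\,\Lambda\big[e_\mu\big(G(\widetilde V_v+\Delta^{C_i})-G(\widetilde V_v)-\nabla G(\widetilde V_v)\cdot\Delta^{C_i}\big)\big]\Big].
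\]
By (L4), the sums $A+A'$ and $X+X'$ at the point $\widetilde V_v$ are $\gtrsim(1-v)\tau/[\mu]$. By \eqref{eq:taylor}, the expression with absolute values inside is
\[
\lesssim[\mu]^{1/2}\,\E_\mu[\tau^{1/2}]\,\Lambda[Y^{3/2}e_\mu]\lesssim\delta\Xi(\mu).
\]
The same bound dominates the integrals over $v$ and $T$. By Lemma \ref{lem:one} and $G(\mm_0)=0$, the sum over $i$, divided by $\delta$, converges in probability to
\[
\sum_iT_i\Lambda_0\big[e_\mu\big(G(\mm_0+\Delta^{C_i})-\nabla G(\mm_0)\cdot\Delta^{C_i}\big)\big].
\]

\emph{The three discs.} Add the vectors $\Delta^{D_i}$ to $V_1$ one at a time. The $i$th addition changes the expectation by $\E_\mu\big[Q[e_\mu(G(V+\Delta^{D_i})-G(V))]\big]/\Psi'$, where $V$ is the sum so far. This is $\lesssim Q[Ye_\mu]/\Psi'\lesssim\delta\Xi$. Since $V-\mm_0\to0$ in probability, the inner integral divided by $\delta$ converges in probability to $Q_0[e_\mu G(\mm_0+\Delta^{D_i})]$.

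Finally, $\omega(\mu)$ times the density of $(T_i)$ converges to $\mu^2e^{-(1+\mu)\tau}$. Adding the three limits gives $J$. Absolute convergence follows from the three bounds and Fatou's lemma.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:two}]
We have to show that $J=-K/6$. Restrict $Q_0$ and $\Lambda_0$ to $\{x+y>\kappa\}$. Then $J=\lim_{\kappa\to0}(J_1+J_2)$, where $J_2$ is the term containing $e_1$ and $J_1$ is the rest. In both we integrate out $\mu$ using $\int\mu^2e^{-\mu L}d\mu=2L^{-3}$.

\emph{The term $J_2$.} Under $\Lambda_0$ we have $x-R=x^2/S$. The average of $\Phi(T_1,T_2+T_3)$ for given $\tau$ is $\tau/6$. So by \eqref{eq:euler},
\begin{align}
J_2&=\Lambda_0\Big[\frac{x^2}Se^{-S};S>\kappa\Big]\int_0^\infty\frac2{\tau^3}\cdot\frac{\tau^2}2\cdot\frac\tau6\,e^{-\tau}d\tau\notag\\
&=\frac19\int_\kappa^\infty\frac{e^{-S}}SdS=\frac19\int_0^\infty e^{-S}\log\frac S\kappa\,dS+o(1).\label{eq:J2}
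\end{align}

\emph{The term $J_1$.} Here the network is a theta graph. It has two outer arcs of lengths $\tau$ and $x$, and a chord of length $y$. We now write $S=\tau+x$ for the outer perimeter. The integrand $G$ is the change that the chord makes to the resistance between the first two marks. The six terms of $J_1$ together cover all anticlockwise triples of marks on the outer circle with at most one mark on the arc $x$. Thus
\[
J_1=\iiint_{x+y>\kappa}\frac{4e^{-S}\,d\tau\,dx\,dy}{(\tau+y)^3(x+y)^3}\int G,
\]
where the last integral is with respect to Lebesgue measure on those triples.

The triples have volume $\lesssim\tau^2S$, and $|G|\le S$. So the region $\{\tau+y\le\kappa\}$ contributes $O(\kappa\log\frac1\kappa)$, and we remove it. The weight and the domain are then symmetric in $\tau$ and $x$. In any triple, exactly one of the two arcs carries at most one mark. We may therefore integrate over all anticlockwise triples and divide by two. These triples have volume $S^3/2$. Exchanging the first two marks shows that the average of $G$ over them is its average over two independent uniform points.

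Let $U=\tau x+xy+y\tau$. Two points at distance $v$ on the arc $x$ have resistance $v-v^2(\tau+y)/U$. Points on the arcs $x$ and $\tau$, at distances $v$ and $v'$ from a common endpoint, have resistance
\[
v+v'-\frac{v^2(\tau+y)+2vv'y+v'^2(x+y)}U .
\]
Integrating, the mean resistance between two uniform points is $\frac16(S-\tau x/S+\tau xy/U)$. Without the chord it is $S/6$, so the average of $G$ is $-\tau^2x^2/(6SU)$. By homogeneity,
\begin{equation}\label{eq:J1}
J_1=-\frac16\int_0^\infty e^{-S}I(\kappa/S)\,dS+o(1),
\end{equation}
where, with $\tau=1-x$,
\[
I(\kappa)=\int_0^1dx\int_0^\infty dy\ \frac{\tau^2x^2\,\mathbf 1\{y+(x\wedge\tau)>\kappa\}}{U(\tau+y)^3(x+y)^3}.
\]

\emph{The integral $I$.} Substitute $v=y/(x+y)$ and $v'=y/(\tau+y)$. The integrand becomes
\[
\Big(\frac{1-v}v+\frac{1-v'}{v'}\Big)\frac{(1-v)^2(1-v')^2}{1-vv'}\,dv\,dv',
\]
on the part of $(0,1)^2$ where $(\frac1v+\frac1{v'}-2)(v\vee v')<1/\kappa$. By symmetry we may replace the integrand by
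\[
\frac{2(1-v)^3(1-v')^2}v\sum_{k\ge0}(vv')^k .
\]
For $k=0$, the restriction is $v>\kappa v'(1+O(\kappa))$ on $\{v\le v'\}$, and it removes only $O(\kappa)$ from the integral over $\{v>v'\}$. This term therefore contributes
\[
2\int_0^1(1-v')^2\Big(\log\frac1{\kappa v'}-\frac{11}6\Big)dv'+o(1)=\frac23\log\frac1\kappa+o(1).
\]
The other terms converge to products of beta integrals, whose sum is
\begin{align*}
\sum_{k\ge1}\frac{24}{k(k+1)^2(k+2)^2(k+3)^2}
&=\sum_{k\ge1}\Big(\frac2{3k}+\frac{12}{k+1}-\frac6{k+2}-\frac{20}{3(k+3)}\Big)\\
&\qquad-\sum_{k\ge1}\Big(\frac6{(k+1)^2}+\frac{12}{(k+2)^2}+\frac2{(k+3)^2}\Big)\\
&=\frac{83}9-\Big(\frac{10\pi^2}3-\frac{427}{18}\Big)=K.
\end{align*}
Hence $I(\kappa)=\frac23\log\frac1\kappa+K+o(1)$. As $I$ is non-increasing, dominated convergence applies in \eqref{eq:J1}. The logarithm cancels against \eqref{eq:J2}, which leaves $J=-K/6$.
\end{proof}

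\section{Volume bounds and resistance estimates for the infinite map}\label{sec:inf}
In this section we pass from the boundary exponents $\zeta_\pm$ to the geometry of $\M_\infty$ around its root. We write $\mathrm{Vol}$ for the sum of the degrees of a set of vertices, and use the following exploration.

\begin{tcolorbox}[colback=white]
\textbf{Antipodal Peeling}
\begin{enumerate}
\item Keep a marked vertex on the boundary of the hole, starting with $\rho$.
\item If the half-perimeter is $P$, peel the $(P+1)$th edge anticlockwise from the mark.
\item If the mark is swallowed, move it to the endpoint of the peeled edge that lies on the remaining hole.
\end{enumerate}
\end{tcolorbox}

\begin{proposition}\label{prop:inf}
Almost surely, there are vertex sets $\mathcal A_\ell$ and functions $f_\ell$ with values in $[0,1]$ and $f_\ell(\rho)=1$ such that, as $\ell\to\infty$:
\begin{enumerate}[(i)]
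\item $|\mathcal A_\ell|\ge\ell^{\alpha-o(1)}$, and $R(\rho,v)\le\ell^{\zeta_++o(1)}$ for all $v\in\mathcal A_\ell$;
\item $\EE(f_\ell)\le\ell^{-\zeta_-+o(1)}$ and $\mathrm{Vol}(\operatorname{supp}f_\ell)\le\ell^{\alpha+o(1)}$;
\item the support of $f_\ell$ is explored before the half-perimeter first exceeds $\ell$.
\end{enumerate}
\end{proposition}

It is enough to prove this with $\zeta_+$ replaced by an arbitrary slightly larger number $\zeta$, which we now fix. By Proposition \ref{prop:mom}, boundary resistances in $\M^{(\ell)}$ have mean $\lesssim\ell^\zeta$.

\subsection{Finite maps}
\begin{lemma}\label{lem:fin}
Let $o$ be the root vertex of $\M^{(\ell)}$. The mean number of edges $\mathsf e(\ell)$ satisfies $\mathsf e(\ell)\lesssim\ell^\alpha$, and $\E\big[\sum_vR(o,v)\big]\lesssim\ell^{\alpha+\zeta}$.
\end{lemma}
\begin{proof}
Delete the edges one at a time as in (P1). A deletion in a component of half-perimeter $k$ isolates a new vertex with probability at least $W^{(k-1)}/W^{(k)}$, which is bounded below. So $\mathsf e(\ell)$ is at most a constant times the mean number of vertices, and (P2) applies. Note also that $\mathsf e-\K\mathsf e=1$ for $\ell\ge1$.

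Let $\Upsilon_k(\ell)$ be the second expectation, restricted to maps with at most $k$ edges. Delete the boundary edge opposite $o$. If this splits the map, the component of $o$ has $\ell_1\ge(\ell-1)/2$, so the outcome has probability $\lesssim(\ell_2+1)^{-a}$. For $v$ in the other component, $R(o,v)$ is its resistance to the root of that component plus an independent term of mean $\lesssim\ell^\zeta$. Hence, for some constant $C$,
\[
\Upsilon_{k}(\ell)\le\K\Upsilon_{k-1}(\ell)+C\ell^\zeta\sum_{\ell_2\le\ell}(\ell_2+1)^{\alpha-a}.
\]
The last term is of order $\ell^{\zeta+1/2}=\ell^{1-a}\ell^{\alpha+\zeta}$. By Lemma \ref{lem:drift}, it is at most $(g-\K g)(\ell)$ for all $\ell\ge1$, where $g=C'g_{\alpha+\zeta}+C''\mathsf e$ with suitable constants. Induction on $k$ gives $\Upsilon_k\le g$, and we let $k\to\infty$.
\end{proof}

Fix a large constant $A$. For a large integer $m$, choose $n$ with $N_n=Am$. Call a two-marked map \emph{good} if the following hold.
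\begin{enumerate}[(G1)]
\item Its arc lengths satisfy $100m\le j\le i-100m$ and $i\le A^2m$.
\item The resistance between the two boundary segments of radius $3m$ around the marks is at least $H(n)/4$.
\item It has at least $m^\alpha$ vertices, and their resistances to the first mark sum to at most $m^{\alpha+\zeta}\log m$.
\end{enumerate}

\begin{lemma}\label{lem:good}
If $A$ is large enough, then $\liminf_{m\to\infty}\mathbf P_n(\text{good})>0$.
\end{lemma}
\begin{proof}
By Proposition \ref{prop:mom}, the Paley--Zygmund inequality and symmetry between the marks, the event $\{R\ge H(n)/2,\ j\le i\}$ has probability bounded below independently of $A$.

Call a bead of the chain \emph{safe} if all four arcs of $M'$ and $M''$ are longer than $3m$. The safe beads lie in series between the two segments in (G2). By \eqref{eq:palm}, the other beads have total mean resistance at most $4H(n)\mathbf P_n(i\le3m)$. Since $(i,j)/N_n$ has a limit law with a density, this is an arbitrarily small multiple of $H(n)$ for large $A$. For the same reason, the probability that $j\le i$ but (G1) fails is small. So is the probability that (G3) fails, by (P2), Lemma \ref{lem:fin} and Markov's inequality.
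\end{proof}

\subsection{Proof of Proposition \ref{prop:inf}}
\emph{Step 1: accumulated volume and resistance.} By (P3), $1/h(P_k)$ is a supermartingale. So from a state above $\ell'$, the chain returns to $[1,\ell]$ with probability at most
\begin{equation}\label{eq:return}
h(\ell)/h(\ell').
\end{equation}
From any state in $[1,\ell]$, it jumps above $16\ell$ with probability $\gtrsim\ell^{1-a}$. The expected time spent in $[1,\ell]$ is therefore $\lesssim\ell^{a-1}$.

By Lemma \ref{lem:fin}, a step from half-perimeter $P$ peels or swallows $\lesssim\sum_{k\le P}k^{\alpha-a}\lesssim P^{1/2}$ edges on average. A step that swallows the mark removes at least half of the boundary, so it has probability $\lesssim P^{1-a}$. In that case the old and new marks are joined by the swallowed map and one edge, so their mean resistance is $\lesssim P^\zeta$.

Over all steps made from half-perimeters at most $\ell$, let $\mathcal V(\ell)$ count the edges peeled or swallowed, and let $\mathcal R(\ell)$ add up the resistances between old and new marks. Summing over dyadic ranges of $P$ gives $\E[\mathcal V(\ell)]\lesssim\ell^\alpha$ and $\E[\mathcal R(\ell)]\lesssim\ell^\zeta$. By the Borel--Cantelli lemma along powers of two, almost surely
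\begin{equation}\label{eq:VR}
\mathcal V(\ell)\le\ell^{\alpha+o(1)},\qquad\mathcal R(\ell)\le\ell^{\zeta+o(1)}.
\end{equation}

\emph{Step 2: swallowing a good map.} Divide the exploration into stages. A stage that starts at half-perimeter $m$ ends when the half-perimeter first exceeds $2A^2m$. Call it \emph{successful} if it begins with the following sequence:
\begin{itemize}
\item at most $m^{a-1}$ small steps;
\item the discovery of a face $F$;
\item at most $m^{a-1}$ further small steps;
\item a step that swallows the mark inside a good map.
\end{itemize}
Here the small steps must together satisfy $\sum|P_{k+1}-P_k|\le m/2$. The swallowed map is marked at the current mark and at the corner created by the gluing, and its arc $i$ runs anticlockwise from the former to the peeled edge.

Fix $(i,j)$ satisfying (G1) with $i+j$ even. Given the small increments, these arc lengths are produced by one degree for $F$ and one final gluing. Each of these two steps has $\nu$-weight $\gtrsim m^{-a}$. The half-perimeter stays in $[m/2,2A^2m]$ and ends at $\frac{i-j}2-1\ge m$, so the factors of $h$ multiply to at least one.

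The absolute value of a $\nu$-step is attracted to a positive $(a-1)$-stable law. So for each of the $\asymp m^{2a-2}$ choices of the two durations, the small increments have total $\nu$-weight bounded below. The pair $(i,j)$ thus occurs with probability $\gtrsim m^{-2}$, while its $\mathbf P_n$-probability is $\lesssim m^{-2}$. Given $(i,j)$, the map has the Boltzmann law in both cases. By Lemma \ref{lem:good}, a stage with large $m$ succeeds with conditional probability bounded below.

Let $m_k$ be the half-perimeter at the start of the $k$th stage, so that $m_k$ grows at least geometrically. A jump from $P$ to above a level $t\ge2P$ has probability $\asymp t^{-\eps}/h(P)$ when $t$ is large. It follows that, given the past, $m_{k+1}/m_k$ exceeds $t$ with probability $\lesssim t^{-\eps}$. By the Borel--Cantelli lemma, almost surely both $\log(m_{k+1}/m_k)$ and the number of stages from the $k$th to the next success are $O(\log k)$. Hence the last successful stage with $2A^2m\le\ell$ has $m=\ell^{1-o(1)}$.

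\emph{Step 3: the set and the function.} Consider the good map $M$ swallowed in this stage. By (G3), at least $m^\alpha/2$ of its vertices are within resistance $2m^\zeta\log m$ of its first mark. That mark is within resistance $\mathcal R(\ell)$ of $\rho$. Taking these vertices as $\mathcal A_\ell$ proves (i).

Just after $F$ is discovered, the older part of the boundary lies within distance $3m/2$ of the mark along the hole. Let $P$ be the half-perimeter at this moment. The subsequent small steps take place at the antipode, and leave untouched every vertex within distance $P-2m$ of the mark. Also $j\le i\le P+m/2$.

The edges outside $M$ therefore fall into two classes with no common vertex. Those that were present before $F$ was discovered meet $M$ only in the first segment of (G2). All the others meet $M$ only in the second segment. Let $f_\ell$ be the unit potential between these two segments on $M$. Extend it by $1$ on the first class and by $0$ on the second. Then $f_\ell(\rho)=1$ and
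\[
\EE(f_\ell)\le4/H(n)\le\ell^{-\zeta_-+o(1)}.
\]
Every edge incident to the support has been peeled or swallowed by the time $M$ is revealed. This proves (iii), and with \eqref{eq:VR} it completes the proof of (ii). \qed

\section{Random walk exponents}\label{sec:rw}
The last step follows the usual route from volume and resistance to the walk (compare \cite{KM08}). We give the details because $\zeta_-$ and $\zeta_+$ need not be equal.

\begin{proof}[Proof of Theorem \ref{thm:ds}]
The resolvent at the root satisfies
\[
g(t):=\sum_{k\ge0}\frac{p_k}{(1+1/t)^{k+1}}=\deg(\rho)\,\sup_f\frac{f(\rho)^2}{\EE(f)+t^{-1}\sum_vf(v)^2\deg(v)} .
\]
Averaging the inequality $f(\rho)^2\le2R(\rho,v)\EE(f)+2f(v)^2$ over $v\in\mathcal A_\ell$ gives $g(t)\le\ell^{o(1)}(\ell^{\zeta_+}+t\ell^{-\alpha})$. Taking $f=f_\ell$ gives $1/g(t)\le\ell^{o(1)}(\ell^{-\zeta_-}+\ell^\alpha/t)$. Optimising over $\ell$, we find that almost surely
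\[
t^{\chi_--o(1)}\le g(t)\le t^{\chi_++o(1)},\qquad\text{where }\ \chi_\pm=\frac{\zeta_\pm}{\alpha+\zeta_\pm}.
\]

The sequence $p_{2k}$ is non-increasing and the odd terms vanish. Hence $kp_{2k}\lesssim g(k)$ and $g(t)\lesssim g(k)+tp_{2k}$. In the second bound take $t=k^{\chi_+/\chi_-+\eta}$ with $\eta>0$ small, so that $g(k)=o(g(t))$. It follows that all limit points of $-2\log p_{2k}/\log k$ lie in
\[
\big[\,2(1-\chi_+),\ 2(1-\chi_-)\chi_+/\chi_-\big].
\]
By \eqref{eq:zeta}, both endpoints equal
\[
\frac{2(1+\eps)}{\frac32+\frac23\eps-\frac{8K}3\eps^2}+o(\eps^2)=\frac43+\frac{20}{27}\eps+\Big(\frac{64K}{27}-\frac{80}{243}\Big)\eps^2+o(\eps^2).
\]
Substituting the value of $K$ gives the stated coefficient.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:dw}]
Fix a small $\eta>0$. All statements below hold with probability tending to one.

By (P4), after $r^{2(1-\eta)/b}$ steps the explored region lies in $B_r$ and the half-perimeter exceeds $\ell=r^{2-3\eta}$. So $f_\ell$ is supported in $B_r$. Similarly, after $r^{2(1+\eta)/b}$ steps the explored region contains $B_{2r}$. By (P4) and \eqref{eq:return}, the half-perimeter has not exceeded $r^{2+3\eta}$ up to that time. Since $\eta$ is arbitrary, \eqref{eq:VR} gives $\mathrm{Vol}(B_r)\le r^{2\alpha+o(1)}$. In particular, $\mathcal A_{\ell'}$ is not contained in $B_r$ when $\ell'=r^{2+\eta}$. Writing $R_r=R(\rho,B_r^c)$, we conclude that
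\[
r^{2\zeta_--o(1)}\le R_r\le r^{2\zeta_++o(1)}.
\]

Let $g_r$ be the Green density from $\rho$ of the walk killed outside $B_r$, so that $E_r=\sum_vg_r(v)\deg(v)$. We have $g_r\le g_r(\rho)=\EE(g_r)=R_r$. Hence $g_r(v)\ge R_r/2$ whenever $R(\rho,v)\le R_r/4$. This applies to all $v\in\mathcal A_\ell$ when $\ell=r^{2\zeta_-/\zeta_+-\eta}$. Therefore
\[
r^{2\zeta_-+2\alpha\zeta_-/\zeta_+-o(1)}\le E_r\le r^{2\zeta_++2\alpha+o(1)}.
\]
Both claims now follow from \eqref{eq:zeta}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:alg}]
Suppose that such a polynomial exists. Then infinitely many of the points lie on a single branch of its zero set above $\alpha=1$. This branch is a convergent Puiseux series in $\eps$ with algebraic coefficients. Along a sequence $\eps\to0$ it agrees with the stated quadratic up to $o(\eps^2)$, so the two have the same coefficient of $\eps^2$. This is impossible because $\pi^2$ is transcendental.
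\end{proof}

\begin{thebibliography}{DMMY26}
\bibitem[Arc20]{Arc20} E.~Archer. Infinite stable looptrees. \emph{Electron. J. Probab.}, 25, 2020. arXiv:1902.01717.
\bibitem[Arc21]{Arc21} E.~Archer. Brownian motion on stable looptrees. \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.}, 57, 2021.
\bibitem[BBCK18]{BBCK18} J.~Bertoin, T.~Budd, N.~Curien, and I.~Kortchemski. Martingales in self-similar growth-fragmentations and their connections with random planar maps. \emph{Probab. Theory Related Fields}, 172, 2018.
\bibitem[BBG12]{BBG12} G.~Borot, J.~Bouttier, and E.~Guitter. A recursive approach to the $O(n)$ model on random maps via nested loops. \emph{J. Phys. A}, 45, 2012.
\bibitem[BC17]{BC17} T.~Budd and N.~Curien. Geometry of infinite planar maps with high degrees. \emph{Electron. J. Probab.}, 22, 2017. arXiv:1602.01328.
\bibitem[BC22]{BC22} T.~Budd and N.~Curien. Simple peeling of planar maps with application to site percolation. \emph{Canad. J. Math.}, 74, 2022. arXiv:1909.10217.
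\bibitem[BCM19]{BCM19} O.~Bernardi, N.~Curien, and G.~Miermont. A Boltzmann approach to percolation on random triangulations. \emph{Canad. J. Math.}, 71, 2019.
\bibitem[BGT87]{BGT87} N.~Bingham, C.~Goldie, and J.~Teugels. \emph{Regular variation}. Cambridge University Press, 1987.
\bibitem[BS14]{BS14} J.~Bj\"ornberg and S.~Stef\'ansson. Recurrence of bipartite planar maps. \emph{Electron. J. Probab.}, 19, 2014.
\bibitem[Bud16]{Bud16} T.~Budd. The peeling process of infinite Boltzmann planar maps. \emph{Electron. J. Combin.}, 23, 2016.
\bibitem[CK14]{CK14} N.~Curien and I.~Kortchemski. Random stable looptrees. \emph{Electron. J. Probab.}, 19, 2014.
\bibitem[CM18]{CM18} N.~Curien and C.~Marzouk. How fast planar maps get swallowed by a peeling process. \emph{Electron. Commun. Probab.}, 23, 2018.
\bibitem[CM20]{CM20} N.~Curien and C.~Marzouk. Markovian explorations of random planar maps are roundish. \emph{Bull. Soc. Math. France}, 148, 2020. arXiv:1902.10624.
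\bibitem[CM21]{CM21} N.~Curien and C.~Marzouk. Infinite stable Boltzmann planar maps are subdiffusive. \emph{Probab. Math. Phys.}, 2, 2021. arXiv:1910.09623.
\bibitem[CMR25]{CMR25} N.~Curien, G.~Miermont, and A.~Riera. The scaling limit of planar maps with large faces. arXiv:2501.18566, 2025.
\bibitem[DMMY26]{DMMY26} I.~{\DJ}ankovi\'c, M.~Markering, J.~Miller, and Y.~Yuan. The scaling limit of random walk and the intrinsic metric on planar critical percolation. arXiv:2604.14122, 2026.
\bibitem[GM21]{GM21} E.~Gwynne and J.~Miller. Random walk on random planar maps: spectral dimension, resistance and displacement. \emph{Ann. Probab.}, 49, 2021.
\bibitem[KM08]{KM08} T.~Kumagai and J.~Misumi. Heat kernel estimates for strongly recurrent random walk on random media. \emph{J. Theoret. Probab.}, 21, 2008.
\bibitem[Lee21]{Lee21} J.~R. Lee. Conformal growth rates and spectral geometry on distributional limits of graphs. \emph{Ann. Probab.}, 49, 2021.
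\bibitem[LGM11]{LGM11} J-F. Le~Gall and G.~Miermont. Scaling limits of random planar maps with large faces. \emph{Ann. Probab.}, 39, 2011.
\bibitem[MY25]{MY25} J.~Miller and Y.~Yuan. Existence and uniqueness of the canonical Brownian motion in non-simple conformal loop ensemble gaskets. Preprint, 2025.
\bibitem[NQSZ23]{NQSZ23} P.~Nolin, W.~Qian, X.~Sun, and Z.~Zhuang. Backbone exponent for two-dimensional percolation. arXiv:2309.05050, 2023.
\bibitem[Ric18]{Ric18} L.~Richier. Limits of the boundary of random planar maps. \emph{Probab. Theory Related Fields}, 172, 2018.
\bibitem[SJO99]{SJO99} O.~Stenull, H.~K. Janssen, and K.~Oerding. Critical exponents for diluted resistor networks. \emph{Phys. Rev. E}, 59, 1999. arXiv:cond-mat/9812413.
\end{thebibliography}
\end{document}
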